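\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\trop}{Trop}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb Z_{\ge0}}
\newcommand{\tB}{\widetilde B}
\newcommand{\g}{\mathbf g}
\newcommand{\z}{\mathbf z}
\newcommand{\dv}{\operatorname{\mathbf{dim}}}

\begin{document}

\title{Stanley--Reisner Degenerations of Cluster Algebras of Infinite Type}
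\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a full rank upper cluster algebra whose quiver has a reddening sequence. We present $A$ by theta functions and show that one initial ideal of this presentation is the Stanley--Reisner ideal of a flag complex $\Delta$ containing the cluster complex. The corresponding Gr\"obner cone has a face for every seed, so one flat family contains the toric degenerations of all seeds. This applies to all Grassmannians and to all marked surfaces except the once-punctured closed ones. For surfaces, $\Delta$ is the complex of tagged arcs and closed curves, the cone meets the tropicalization in its totally positive part, and the family has universal coefficients. This solves, for these surfaces, a problem of Bossinger, Mohammadi and N\'ajera Ch\'avez. For Grassmannians and unipotent cells we prove that the cluster scattering diagram detects every semistable module of the Jacobian algebra. Hence its walls determine $\Delta$ and cut the lattice of $\g$-vectors into unimodular simplicial cones.
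\end{abstract}

\maketitle

\section{Introduction}

A maximal cone in the Gr\"obner fan of an ideal determines a monomial basis of the quotient and a flat family containing the initial degenerations of all its faces. Bossinger, Mohammadi and N\'ajera Ch\'avez \cite{BMN} found that for $\Gr(2,\C^N)$ and $\Gr(3,\C^6)$ one such cone encodes the whole cluster structure. Its initial ideal is the Stanley--Reisner ideal of the cluster complex, its faces include the toric degenerations of all seeds, and its family is the cluster algebra with universal coefficients. Ilten, N\'ajera Ch\'avez and Treffinger \cite{INT} constructed the cone and the family for every cluster algebra of finite type.

Most cluster algebras have infinite type, and \cite{BMN} poses the problem of extending the theory to those coming from surfaces. There are two obstacles. Cluster monomials no longer span, so the cluster complex has to be enlarged. Moreover, the polynomial ring is not Noetherian, so the division algorithm need not terminate. We overcome both for every quiver $Q$ with a reddening sequence, including those of wild type.

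More precisely, let $Q$ have $n$ vertices and let $\Lambda$ be the Jacobian algebra of a nondegenerate potential. A $\Lambda$-module $X$ defines a convex function on $\R^n$,
\begin{equation}\label{eq:f}
f_X(p):=\max_{L\subseteq X}\ p\cdot\dv L .
\end{equation}
Two vectors are \emph{compatible} if every $f_X$ is additive on them. A non-zero integral vector is \emph{prime} if it is not the sum of two non-zero compatible integral vectors. Let $\Delta$ be the flag complex of pairwise compatible primes. Let $A$ be a full rank upper cluster algebra with mutable quiver $Q$. Let $S$ be the polynomial ring, over the ring of frozen variables, with one variable for each prime. Sending each variable to the corresponding theta function of \cite{GHKK} defines a map $S\to A$, whose kernel we denote by $I$.

\begin{Theorem}[Theorem~\ref{thm:family}]
Suppose that $Q$ has a reddening sequence.
\begin{itemize}
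\item[$(i)$] The monomials supported on faces of $\Delta$ form a basis of $A$ that contains the cluster monomials. The ideal $I$ is generated by one straightening relation for each non-edge of $\Delta$.
\item[$(ii)$] These relations form a Gr\"obner basis for every weight in a cone $C$, and the initial ideal of an interior weight is the Stanley--Reisner ideal $I_\Delta$.
\item[$(iii)$] There is a free algebra $\tilde A$ over a monoid algebra that has $A$, $S/I_\Delta$ and all $S/\init_w(I)$ with $w\in C$ among its fibers.
\end{itemize}
\end{Theorem}

The main point is that every $\Lambda$-module, rigid or not, gives a weight in $C$. Together these weights separate all incompatible primes, and the injective modules force the division algorithm to terminate. The cone $C$ then plays the same role as in finite type.

\begin{Theorem}[Theorems~\ref{thm:faces} and~\ref{thm:univ}]\label{thm:intro2}
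Every seed determines a face of $C$ whose initial ideal is the toric ideal of the $\g$-vectors with respect to that seed. Moreover, $C\cap\trop(I)\subseteq\trop^+(I)$, and the algebra with principal coefficients at any seed is a pull-back of $\tilde A$. If the $\g$-fan of $Q^{\rm op}$ is dense, then $C\cap\trop(I)=\trop^+(I)$ and every extension of $A$ by geometric coefficients is a pull-back of $\tilde A$.
\end{Theorem}

\medskip\noindent{\bf Surfaces and Grassmannians.}
For surfaces the complex $\Delta$ is explicit, and we obtain the extension asked for in \cite{BMN}.

\begin{Theorem}[Theorem~\ref{thm:surfaces}]
Let $Q$ come from a connected marked surface other than a once-punctured closed surface. Then $\Delta$ is the complex of tagged arcs and essential simple closed curves, and the standard monomials are the bangles. Moreover, $C\cap\trop(I)=\trop^+(I)$, and every extension of $A$ by geometric coefficients is a pull-back of $\tilde A$.
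\end{Theorem}

In wild type there is no such model, and the definition of $\Delta$ involves all modules of a wild algebra. One would like to read $\Delta$ from the cluster scattering diagram $\mathfrak D$, which depends only on $Q$. By Qin \cite{Qin} and Mou \cite{Mou}, every wall of $\mathfrak D$ carries a semistable module. The converse does not follow from their work: wall functions are Euler characteristics, and these can vanish on non-empty moduli spaces. We prove the converse when the potential has an acyclic cut (Definition~\ref{def:cut}). This is the case for Grassmannians and for unipotent cells of symmetric Kac--Moody groups.

\begin{Theorem}[Theorem~\ref{thm:walls} and Corollary~\ref{cor:walls}]
Suppose that $Q$ has a reddening sequence and that the potential has an acyclic cut. For every $\xi\in\mathbb Q^n$, the dimension vectors of the $\xi$-semistable $\Lambda$-modules and the normal vectors of the walls of $\mathfrak D$ through $\xi$ span the same subspace. Hence two integral vectors are compatible if and only if no wall crosses the open segment between them.
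\end{Theorem}

In particular, the Pl\"ucker algebra of every Grassmannian degenerates to the Stanley--Reisner ring of a flag complex determined by its scattering diagram (Theorem~\ref{thm:Gr}).

Our proofs rest on two recent results. Yan and Zhu \cite{YZ} proved that integral weights of a finite-dimensional algebra decompose uniquely into compatible primes. Cheung, Magee, Mandel and Muller \cite{CMMM} proved valuative independence and reciprocity for theta functions. The functions $f_X$ come from \cite{BKT,Fei}. In finite type, Ilten and So \cite{IS} obtained weights in $C$ from compatibility degrees, and \cite{INT2} deforms the finite complexes of $\tau$-tilting finite algebras. Bossinger \cite{Bos} placed the toric degenerations of seeds in the positive tropicalization of finite presentations. Reading and Stella construct universal coefficients in affine type \cite{RS2}. They also define a basis of products of theta functions when the mutation fan is rational, simplicial and integral \cite{RS}; our standard monomials are an analogue that needs no such hypothesis.

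We do not treat skew-symmetrizable matrices or quivers without a reddening sequence. We also do not decide whether the last sentence of Theorem~\ref{thm:intro2} holds without the density hypothesis.

\medskip\noindent{\bf Structure of the paper.}
Section~\ref{sec:prelim} collects the results we use. In Section~\ref{sec:families} we construct the cone and the family, and we study toric fibers and coefficients. Section~\ref{sec:walls} compares $\Delta$ with the scattering diagram. Section~\ref{sec:applications} treats surfaces and Grassmannians.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$. We write $[a]_+=\max(a,0)$, $\mathbf 1=(1,\dots,1)$, and $|d|=\mathbf 1\cdot d$ for $d\in\N^n$.

\subsection{Cluster algebras and theta functions}

Fix an ice quiver without loops or $2$-cycles, with mutable vertices $1,\dots,n$ and frozen vertices $n+1,\dots,m$. As in \cite{DWZ}, put $b_{ij}=\#\{j\to i\}-\#\{i\to j\}$. Let $\tB$ be the $m\times n$ extended exchange matrix, $B$ its top square submatrix and $Q$ the mutable part of the quiver. \emph{Throughout, $\tB$ has rank $n$ and $Q$ has a reddening sequence.} The second condition means that the negative orthant is a cone of the $\g$-fan. For $p\in\R^m$ we denote its first $n$ entries by $\bar p$.

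Let $U$ be the upper cluster algebra with frozen variables inverted. A seed $s$ has extended cluster $\mathbf x_s$ and matrix $\tB_s$. The initial extended cluster is $\mathbf x=(x_1,\dots,x_m)$. Mutation of $Y$-variables at $k\le n$ and its tropicalization are given by $y_k'=y_k^{-1}$, $p'_k=-p_k$ and
\begin{equation}\label{eq:mut}
y'_j=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}},\qquad
p'_j=p_j+[b_{kj}]_+p_k-b_{kj}[p_k]_+\qquad(j\ne k).
\end{equation}
Composing the maps $p\mapsto p'$ gives a bijection $\g_s\colon\Z^m\to\Z^m$ for each seed $s$.

For $\nu\in\R^m$, let $\val_\nu(\phi)$ be the minimum of $\nu\cdot p$ over the monomials $\mathbf x^p$ of a Laurent polynomial $\phi$. For a Laurent polynomial $\Phi$ in $y_1,\dots,y_m$, let $\Phi^T(p)$ be the maximum of $p\cdot\nu$ over the monomials $\mathbf y^\nu$ of $\Phi$. This extends to rational functions, and its value is the same in the coordinates $(\mathbf y,p)$ and $(\mathbf y',p')$.

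\begin{Theorem}[\cite{GHKK}, see also \cite{Qin}]\label{thm:theta}
The theta functions $\vartheta_p$, $p\in\Z^m$, form a basis of $U$ with non-negative integral structure constants. It contains the cluster monomials, and $\vartheta_{p+e_j}=x_j\vartheta_p$ for frozen $j$. In every seed $s$,
\[
\vartheta_p=\mathbf x_s^{\g_s(p)}\Big(1+\sum_{0\ne d\in\N^n}c_d\,\mathbf x_s^{\tB_sd}\Big)\qquad\text{with }c_d\ge0 .
\]
The regular functions on the cluster $\mathcal X$-variety also have a basis of theta functions.
\end{Theorem}

We say that a Laurent polynomial of this shape is \emph{pointed} at $\g_s(p)$. A Laurent polynomial in $\mathbf y$ is regular on $\mathcal X$ as soon as it stays Laurent after each of the $n$ mutations \eqref{eq:mut}, see \cite[Section~3]{GHK}.

\begin{Theorem}[{\cite[Theorem~1.1]{CMMM}}]\label{thm:CMMM}
For every $\nu\in\R^m$ we have $\val_\nu(\sum c_p\vartheta_p)=\min_{c_p\ne0}\val_\nu(\vartheta_p)$. Likewise, if $\Phi$ is regular on $\mathcal X$, then $\Phi^T$ is the maximum of $\vartheta^T$ over the theta functions $\vartheta$ occurring in $\Phi$. For each theta function $\vartheta$ on $\mathcal X$ there is $\nu\in\Z^m$ with $\vartheta^T(p)=-\val_\nu(\vartheta_p)$ for all $p$.
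\end{Theorem}

Suppose that $\vartheta_r$ occurs in $\vartheta_p\vartheta_q$. By positivity, every monomial of $\vartheta_r$ occurs in the product. This gives the first of the following inequalities, and Theorem~\ref{thm:CMMM} then gives the second for every regular function $\Phi\neq0$ on $\mathcal X$:
\begin{equation}\label{eq:subadd}
\val_\nu(\vartheta_r)\ge\val_\nu(\vartheta_p)+\val_\nu(\vartheta_q),\qquad
\Phi^T(r)\le\Phi^T(p)+\Phi^T(q).
\end{equation}

\subsection{Jacobian algebras}

Fix a nondegenerate potential $W$ on $Q$. Its Jacobian algebra $\Lambda$ is finite-dimensional because $Q$ has a reddening sequence \cite{KD}. Modules are finite-dimensional representations, and $S_k$ is the simple module at $k$. The $F$-polynomial and $\g$-vector of a module $X$ are
\[
F_X=\sum_d\chi(\Gr_d(X))\,\mathbf y^d,\qquad
\g(X)_k=\dim\Ext^1(S_k,X)-\dim\Hom(S_k,X).
\]

\begin{Theorem}[{\cite[Lemma~5.2]{DWZ}}]\label{thm:DWZ}
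For every module $X$ and every $k\le n$ there are a module $X'$ over the Jacobian algebra of $\mu_k(Q,W)$ and integers $\ell,\ell'$ such that
\[
\ell-\ell'=\g(X)_k\qquad\text{and}\qquad(1+y_k)^{\ell}F_X(\mathbf y)=(1+y'_k)^{\ell'}F_{X'}(\mathbf y').
\]
\end{Theorem}

For $p\in\R^n$ write $p(L)=p\cdot\dv L$. A submodule attaining the maximum in \eqref{eq:f} is a \emph{$p$-maximizer}. Sums and intersections of $p$-maximizers are $p$-maximizers. So for generic $p$ the maximizer is unique and contributes $1$ to $F_X$. Hence $F_X^T=f_X$. The module $X$ is \emph{$p$-semistable} if both $0$ and $X$ are $p$-maximizers.

\begin{Definition}
Vectors $p,q\in\R^n$ are \emph{compatible} if $f_X(p+q)=f_X(p)+f_X(q)$ for all $X$. Equivalently, they have a common maximizer in every module. We write $\mathcal P$ for the set of primes in $\Z^n$, as defined in the introduction, and $\Delta$ for the complex of sets of pairwise compatible primes.
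\end{Definition}

Compatibility is a closed condition and is invariant under positive rescaling of $p$ or $q$. Taking $X=S_k$ shows that compatible vectors are \emph{sign-coherent}, that is, $p_kq_k\ge0$ for all $k$.

\begin{Theorem}[{\cite[Proposition~2.5 and Theorem~A]{YZ}}]\label{thm:YZ}
Every $f_X$ is linear on the cone spanned by pairwise compatible vectors. Every $p\in\Z^n$ is uniquely a positive integral combination of the vertices of a face of $\Delta$. Every face is part of a basis of $\Z^n$.
\end{Theorem}

\begin{proof}
We include a short version of the tilting argument of \cite{YZ}. Let $p_1,\dots,p_l$ be pairwise compatible, and let $L_i\subseteq X$ be the smallest $p_i$-maximizer. Then $L_i$ is the only $p_i$-maximizer of itself, so it is also a $p_j$-maximizer of itself. Thus $p_j\ge0$ on all quotients of $L_i$, and $\sum_i L_i$ is a $p_j$-maximizer of $X$ for every $j$. This proves the first claim.

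For $p\in\Z^n$ let $\sigma$ be the cone of those $q$ for which every $p$-maximizer is a $q$-maximizer. Its elements are pairwise compatible. It contains the summands of any decomposition of one of its elements into pairwise compatible vectors.

Let $\mathcal T$ consist of the modules with $p\ge0$ on all quotients, and $\mathcal F$ of those with $p<0$ on all non-zero submodules. This is a torsion pair \cite{BKT}. On the tilted heart $\mathcal H=\langle\mathcal F[1],\mathcal T\rangle$ the function $p$ is non-negative, and it vanishes exactly on the category $\mathcal W$ of $p$-semistable modules. A submodule $L\subseteq X$ is a $p$-maximizer if and only if $L\in\mathcal T$ and $X/L$ is an extension of an object of $\mathcal F$ by one of $\mathcal W$. So $\sigma$ consists of the $q$ that are non-negative on $\mathcal H$ and zero on $\mathcal W$.

As $p$ is integral, all objects of $\mathcal H/\mathcal W$ have finite length. Let $U_i$ be its simple objects, and let $a_i\in\Hom(K_0(\mathcal H),\Z)=\Z^n$ be the multiplicity of $U_i$. Then $a_i\in\sigma$, $a_i(U_j)=\delta_{ij}$, and $q=\sum q(U_i)a_i$ for all $q\in\sigma$. Hence the $a_i$ are part of a basis and freely generate $\sigma\cap\Z^n$. They are therefore exactly the primes in $\sigma$, and the remaining claims follow.
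\end{proof}

\begin{Lemma}\label{lem:mutation}
Let $p,q\in\Z^m$ and let $s$ be a seed. If $\bar p$ and $\bar q$ are compatible, then $\g_s(p+q)=\g_s(p)+\g_s(q)$, and the mutable parts of $\g_s(p)$ and $\g_s(q)$ are sign-coherent. Moreover, the cluster complex is a subcomplex of $\Delta$.
\end{Lemma}

\begin{proof}
Since $p_kq_k\ge0$, the map $p\mapsto p'$ in \eqref{eq:mut} is additive on $p$ and $q$. Apply Theorem~\ref{thm:DWZ} to a module $Y$ of $\mu_k(Q,W)$ and tropicalize. This gives a $\Lambda$-module $X$ with
\[
f_Y(\bar p')+\ell[-p_k]_+=f_X(\bar p)+\ell'[p_k]_+
\]
for all $p$. So $\bar p'$ and $\bar q'$ are compatible for $\mu_k(Q,W)$. By symmetry, compatibility is invariant under mutation, and the first claim follows by induction. In its own seed, a cluster has truncated $\g$-vectors $e_1,\dots,e_n$. These are pairwise compatible, and they are prime by sign-coherence.
\end{proof}

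\section{Families of Gr\"obner degenerations}\label{sec:families}

\subsection{Weights from modules}

\begin{Definition}
A function $h\colon\Z^m\to\R$ is \emph{admissible} if
\begin{itemize}
\item[$(a)$] $h(r)\ge h(p)+h(q)$ whenever $\vartheta_r$ occurs in $\vartheta_p\vartheta_q$, and
\item[$(b)$] $h(p+q)=h(p)+h(q)$ whenever $\bar p$ and $\bar q$ are compatible.
\end{itemize}
A vector $\nu\in\R^m$ is \emph{admissible} if the function $p\mapsto\val_\nu(\vartheta_p)$ is.
\end{Definition}

\begin{Proposition}\label{prop:weights}
\begin{itemize}
\item[$(i)$] Let $X$ be a $\Lambda$-module and choose $\nu\in\mathbb Q^m$ with $\tB^T\nu=-\g(X)$. Then $h_X(p):=-f_X(\bar p)-\nu\cdot p$ is admissible.
\item[$(ii)$] Let $s$ be a seed and let $\eta\in\R^m$ satisfy $\tB_s^T\eta\ge0$. Then $h(p)=\eta\cdot\g_s(p)$ is admissible. It equals $\val_\nu(\vartheta_p)$ for $\nu=(h(e_1),\dots,h(e_m))$.
\item[$(iii)$] If the $\g$-fan of $Q^{\rm op}$ is dense, then every $\nu\in\R^m$ is admissible.
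\end{itemize}
\end{Proposition}

\begin{proof}
$(i)$ Property $(b)$ holds by definition. Replacing $X$ by a direct sum of copies of itself, we may assume that $\nu$ is integral. Put $\Phi=\mathbf y^\nu F_X$, so that $h_X=-\Phi^T$. Under mutation at $k$, the monomial $\mathbf y^\nu$ becomes a monomial in $\mathbf y'$ times the power of $1+y_k$ with exponent $\sum_jb_{kj}\nu_j=\g(X)_k$. By Theorem~\ref{thm:DWZ},
\[
(1+y_k)^{\g(X)_k}F_X(\mathbf y)=(y'_k)^{\ell'}F_{X'}(\mathbf y').
\]
So $\Phi$ is regular on $\mathcal X$, and $(a)$ follows from \eqref{eq:subadd}.

$(ii)$ By Theorem~\ref{thm:theta}, $h(p)$ is the value on $\vartheta_p$ of the monomial valuation with weight $\eta$ in the seed $s$. This value equals $\val_\nu(\vartheta_p)$, because $\vartheta_p$ is subtraction-free in $\mathbf x$ and $\mathbf x$ is subtraction-free in $\mathbf x_s$. Now $(a)$ follows from \eqref{eq:subadd} and $(b)$ from Lemma~\ref{lem:mutation}.

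$(iii)$ Admissible vectors form a closed set, since $\val_\nu(\vartheta_p)$ is continuous in $\nu$. A vector $\nu$ arises in $(ii)$ exactly when the row $\nu^T\tB$, mutated as a coefficient row, becomes non-negative in some seed. These rows form the support of the $\g$-fan of $Q^{\rm op}$, see \cite{Rea}.
\end{proof}

\subsection{Standard monomials}

Fix a set $J$ of frozen vertices such that $e_j$ is admissible for all $j\in J$, and put
\[
A:=\{\phi\in U\colon\val_{e_j}(\phi)\ge0\text{ for all }j\in J\}.
\]
This is the upper cluster algebra in which the $x_j$ with $j\in J$ are not inverted. One may always take $J=\emptyset$. The order of vanishing along $x_j$ is independent of the seed. So by Proposition~\ref{prop:weights}$(ii)$ one may include any $j$ whose row in some $\tB_s$ is non-negative.

For $a\in\mathcal P$ let $\tilde a\in\Z^m$ be the unique lift with $\val_{e_j}(\vartheta_{\tilde a})=0$ for all frozen $j$. Every cluster variable is of the form $\vartheta_{\tilde a}$. Let
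\[
S:=\C[x_j\colon j\in J]\big[x_j^{\pm1}\colon j\notin J\text{ frozen}\big][z_a\colon a\in\mathcal P],
\]
and let $I$ be the kernel of the map $S\to A$ given by $z_a\mapsto\vartheta_{\tilde a}$.

Let $E$ be the free abelian group on the variables of $S$, with $\epsilon_a$ the basis vector of $z_a$. We write $\z^\alpha$, $\alpha\in E$, for a monomial in the $z_a$ times a Laurent monomial in the frozen variables, and $\vartheta^\alpha$ for its image in $U$. Let $\g\colon E\to\Z^m$ be the linear map sending $\epsilon_a$ to $\tilde a$ and the basis vector of $x_j$ to $e_j$. We call $\alpha$ \emph{standard} if the primes in its support form a face of $\Delta$. By Theorem~\ref{thm:YZ}, $\g$ is a bijection from the standard exponents to $\Z^m$.

A \emph{weight} is a linear map $w\colon E\to\R$. An admissible function $h$ defines the weight $w_h$ that takes the value $h(\tilde a)$ on $z_a$ and $h(e_j)$ on $x_j$. By $(b)$ and Theorem~\ref{thm:YZ},
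\begin{equation}\label{eq:standard weight}
w_h(\beta)=h(\g(\beta))\qquad\text{for standard }\beta .
\end{equation}
For any $\nu\in\R^m$ we also define the weight $w_\nu(\alpha):=\val_\nu(\vartheta^\alpha)$.

For exponents of monomials we write $\alpha\preceq\beta$ if
\[
\g(\beta)\in\g(\alpha)+\tB\N^n\qquad\text{and}\qquad w_h(\beta)\ge w_h(\alpha)\text{ for all admissible }h .
\]
The following lemma takes the place of the Noetherian property.

\begin{Lemma}\label{lem:finite}
For each $\alpha$ there are only finitely many monomials $\z^\beta$ with $\beta\succeq\alpha$.
\end{Lemma}

\begin{proof}
Write $\g(\beta)=\g(\alpha)+\tB d$. For $h=h_X$, the inequality $w_h(\beta)\ge w_h(\alpha)$ reads
\begin{equation}\label{eq:bound}
\sum_a\beta_af_X(a)-\g(X)\cdot d\le\sum_a\alpha_af_X(a).
\end{equation}
Let $X$ be the sum of the indecomposable injective modules. Then $\g(X)=-\mathbf 1$ and $f_X\ge0$, so $|d|$ is bounded. Hence $\g(\beta)$ lies in a finite set.

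Now let $X=\bigoplus_kS_k$. Then \eqref{eq:bound} bounds $\sum_{a,k}\beta_a[a_k]_+$. As $\sum_a\beta_aa$ is bounded, so is $\sum_{a,k}\beta_a|a_k|$. This leaves finitely many choices for $(\beta_a)_{a\in\mathcal P}$. The frozen exponents are then determined by $\g(\beta)$.
\end{proof}

\begin{Proposition}\label{prop:basis}
The standard monomials of $S$ map to a basis of $A$. Every $\vartheta^\alpha$ is an integral combination of standard monomials $\vartheta^\beta$ with $\beta\succeq\alpha$. If $\nu$ is admissible, then for every combination of standard monomials
\begin{equation}\label{eq:adapted}
\val_\nu\Big(\sum c_\beta\vartheta^\beta\Big)=\min_{c_\beta\ne0}w_\nu(\beta).
\end{equation}
\end{Proposition}

\begin{proof}
We first work in $U$. The element $\vartheta^\alpha$ is pointed at $\g(\alpha)$. So it equals $\vartheta_{\g(\alpha)}$ plus an integral combination of $\vartheta_r$ with $r\in\g(\alpha)+\tB(\N^n\setminus\{0\})$. By $(a)$, every $\vartheta_r$ in this expansion, including the first, satisfies $h(r)\ge w_h(\alpha)$ for all admissible $h$. By \eqref{eq:standard weight}, $r=\g(\beta)$ for a standard $\beta\succeq\alpha$.

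Apply this to every standard $\beta\succeq\alpha$. There are finitely many by Lemma~\ref{lem:finite}, and the families $(\vartheta^\beta)$ and $(\vartheta_{\g(\beta)})$ indexed by them are related by a unitriangular integral matrix. Inverting it proves the second claim and shows that the standard monomials form a basis of $U$.

Both changes of basis respect $\preceq$. So for admissible $\nu$ and any $c\in\R$, the standard $\vartheta^\beta$ with $w_\nu(\beta)\ge c$ have the same span as the $\vartheta_p$ with $\val_\nu(\vartheta_p)\ge c$. Theorem~\ref{thm:CMMM} now gives \eqref{eq:adapted}. Finally, $w_{e_j}(\beta)$ is the exponent of $x_j$ in $\z^\beta$. So \eqref{eq:adapted} for $\nu=e_j$, $j\in J$, gives the first claim.
\end{proof}

\subsection{The Gr\"obner cone and its family}

For incompatible primes $a$ and $b$, Proposition~\ref{prop:basis} gives the \emph{straightening relation}
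\[
R_{ab}:=z_az_b-\sum_{\beta\text{ standard}}c^\beta_{ab}\,\z^\beta\in I .
\]
As in \cite{BMN}, the initial form $\init_w(\phi)$ is the sum of the terms of minimal weight, and $\init_w(I)$ is the ideal spanned by the initial forms of elements of $I$.

\begin{Definition}
Let $\mathsf M\subseteq E$ be the monoid generated by the vectors $\beta-\epsilon_a-\epsilon_b$ with $c_{ab}^\beta\ne0$. The \emph{Gr\"obner cone} $C$ is the set of weights that are non-negative on $\mathsf M$. A weight is \emph{interior} if it is positive on all these generators. The \emph{lifted algebra} is
\[
\tilde A:=(\C[\mathsf M]\otimes S)\big/\big\langle\tilde R_{ab}\big\rangle,\qquad
\tilde R_{ab}:=z_az_b-\sum_\beta c^\beta_{ab}\,\mathbf t^{\beta-\epsilon_a-\epsilon_b}\z^\beta .
\]
\end{Definition}

By Proposition~\ref{prop:basis}, $w_h\in C$ for every admissible $h$.

\begin{Theorem}\label{thm:family}
\begin{itemize}
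\item[$(i)$] The relations $R_{ab}$ generate $I$. For every $w\in C$, their initial forms generate $\init_w(I)$ and the standard monomials form a basis of $S/\init_w(I)$.
\item[$(ii)$] Interior weights exist, and their initial ideal is $I_\Delta$.
\item[$(iii)$] The algebra $\tilde A$ is a free $\C[\mathsf M]$-module with basis the standard monomials. Its fiber at a point where no $\mathbf t^\mu$ vanishes is isomorphic to $A$. For $w\in C$, its fiber at the point with $\mathbf t^\mu=1$ if $w(\mu)=0$, and $\mathbf t^\mu=0$ otherwise, is $S/\init_w(I)$.
\end{itemize}
\end{Theorem}

\begin{proof}
We first construct an interior weight. Let $\mu=\beta-\epsilon_a-\epsilon_b$ be a generator of $\mathsf M$, and write $\g(\mu)=\tB d$ with $d\in\N^n$. If $d\ne0$, take $h(p)=\eta\cdot p$ with $\tB^T\eta=\mathbf 1$. Then $w_h(\mu)=|d|>0$. If $d=0$, take $h=h_X$ for a module $X$ with $f_X(a+b)<f_X(a)+f_X(b)$. By \eqref{eq:standard weight},
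\[
w_h(\mu)=f_X(a)+f_X(b)-f_X(a+b)>0 .
\]
There are countably many generators, so we obtain weights $w_1,w_2,\ldots\in C$ such that each generator is positive for one of them. Enumerate the variables, and rescale $w_i$ to have absolute value at most $2^{-i}$ on the first $i$ of them. Then $w^\circ=\sum w_i$ converges on every variable and is interior.

Next consider the division algorithm. A non-standard monomial $\z^\alpha$ is divisible by some $z_az_b$ with $a,b$ incompatible. Subtracting a multiple of $R_{ab}$ replaces it by monomials $\z^{\alpha'}$ with $\alpha'\succeq\alpha$, $\alpha'-\alpha\in\mathsf M$ and $w^\circ(\alpha')>w^\circ(\alpha)$. By Lemma~\ref{lem:finite} this process terminates. The same holds for division by the $\init_w(R_{ab})$ with $w\in C$, and by the $\tilde R_{ab}$.

$(i)$ The standard monomials span $S/\langle R_{ab}\rangle$ and are independent in $S/I$. So the $R_{ab}$ generate $I$.

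Let $N(\z^\alpha)$ be the standard expansion of $\z^\alpha$. For $w\in C$, all its terms have weight at least $w(\alpha)$. A non-zero $\phi\in I$ is a linear combination of the polynomials $\z^\alpha-N(\z^\alpha)$, where $\z^\alpha$ runs over the non-standard monomials of $\phi$. So $\init_w(\phi)$ contains a non-standard monomial. Every non-zero $w$-homogeneous element of $\init_w(I)$ is such an initial form. Hence the standard monomials are independent in $S/\init_w(I)$. They span $S/\langle\init_w(R_{ab})\rangle$ by the division algorithm, and both claims follow.

$(ii)$ For interior $w$ we have $\init_w(R_{ab})=z_az_b$. These monomials generate $I_\Delta$ because $\Delta$ is flag.

$(iii)$ The standard monomials span $\tilde A$ by the division algorithm. The $\C[\mathsf M]$-algebra map to $\C[E]\otimes A$ given by $\z^\alpha\mapsto\mathbf t^{-\alpha}\vartheta^\alpha$ kills every $\tilde R_{ab}$ and sends the standard monomials to independent elements. So they form a basis. A homomorphism $\mathsf M\to\C^*$ extends to $E$, and rescaling the variables by the extension identifies the fiber with $A$. At the point attached to $w$, the relation $\tilde R_{ab}$ becomes $\init_w(R_{ab})$.
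\end{proof}

In finite type the cluster cones cover $\R^n$. So $\Delta$ is the cluster complex, and $C$ is the cone of \cite{BMN,INT}.

\begin{Remark}
For $J=\emptyset$ the same proof applies to the complex defined by the modules of a quotient $\Lambda'$ of $\Lambda$. One needs that all $S_k$ are $\Lambda'$-modules and that some $\Lambda'$-module has a $\g$-vector over $\Lambda$ with only negative entries. If $Q$ is acyclic, a semisimple module has this property. Thus the complex of every admissible quotient of $\C Q$ is an initial complex of the acyclic cluster algebra $U$.
\end{Remark}

\subsection{Toric degenerations and positivity}

Let $\trop(I)$ be the set of weights $w$ for which $\init_w(I)$ contains no monomial. Let $\trop^+(I)$ be the set of those for which it contains no non-zero polynomial with non-negative coefficients. For a seed $s$, let $\gamma_s\colon E\to\Z^m$ be the linear map sending $\alpha$ to the vector at which $\vartheta^\alpha$ is pointed in $s$. Put
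\[
C_s:=\{\eta\cdot\gamma_s\colon\eta\in\R^m,\ \tB_s^T\eta\ge0\}.
\]

\begin{Theorem}\label{thm:faces}
\begin{itemize}
\item[$(i)$] For every seed $s$, the cone $C_s$ is an $m$-dimensional face of $C$. The initial ideal of its relative interior is the kernel of $\z^\alpha\mapsto\mathbf x_s^{\gamma_s(\alpha)}$, which is binomial and prime.
\item[$(ii)$] We have $C\cap\trop(I)\subseteq\trop^+(I)=\{w_\nu\colon\nu\in\R^m\}$.
\item[$(iii)$] If $\nu$ is admissible, then $w_\nu\in C$ and $\init_{w_\nu}(I)$ is prime. In particular, $C\cap\trop(I)=\trop^+(I)$ if the $\g$-fan of $Q^{\rm op}$ is dense.
\end{itemize}
\end{Theorem}

\begin{proof}
$(i)$ Proposition~\ref{prop:weights}$(ii)$ gives $C_s\subseteq C$. By Lemma~\ref{lem:mutation}, $\gamma_s(\beta)=\g_s(\g(\beta))$ for standard $\beta$, so $\gamma_s$ is injective on standard exponents. Compare pointed expansions in $s$. Every $\beta$ in $R_{ab}$ satisfies $\gamma_s(\beta-\epsilon_a-\epsilon_b)\in\tB_s\N^n$. This vector is zero for exactly one $\beta=\beta_{ab}$, whose coefficient is $1$.

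So on the relative interior of $C_s$ the initial form of $R_{ab}$ is $z_az_b-\z^{\beta_{ab}}$. These binomials reduce each monomial to the standard monomial with the same value of $\gamma_s$. Hence they generate the stated kernel.

Now let $w$ lie in the face of $C$ on which all $\beta_{ab}-\epsilon_a-\epsilon_b$ vanish. The reduction preserves $w$, so $w=\eta\cdot\gamma_s$ for some $\eta$. The exchange relations of $s$ are among the $R_{ab}$, and they force $\tB_s^T\eta\ge0$. So this face is $C_s$.

$(ii)$ Every element of $\init_{w_\nu}(I)$ vanishes when each $z_a$ is replaced by the $\nu$-initial form of $\vartheta_{\tilde a}$. These forms have positive coefficients, so $w_\nu\in\trop^+(I)$.

Conversely, let $w$ be a weight and let $\nu$ list its values on $x_1,\dots,x_m$. For a non-initial prime $a$, choose a monomial $M$ in the initial cluster such that $P=M\vartheta_{\tilde a}$ is a polynomial in $\mathbf x$. Then $\phi=Mz_a-P$ lies in $I$, and $P$ has positive coefficients. If $w\in\trop^+(I)$, then $\init_w(\phi)$ must contain both $Mz_a$ and a term of $P$. The same holds if $w\in C\cap\trop(I)$: indeed $P=N(Mz_a)$, so $Mz_a$ occurs in $\init_w(\phi)$, and it cannot occur alone. In both cases $w(\epsilon_a)=\val_\nu(\vartheta_{\tilde a})$. Thus $w=w_\nu$.

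$(iii)$ We know that $w_\nu\in C$. By \eqref{eq:adapted} and Theorem~\ref{thm:family}$(i)$, $S/\init_{w_\nu}(I)$ is the associated graded algebra of $A$ for the valuation $\val_\nu$. So it is a domain. The last claim follows from $(ii)$ and Proposition~\ref{prop:weights}$(iii)$.
\end{proof}

\begin{Remark}
By $(i)$, the generators of $A$ form a Khovanskii basis for the $\g$-vector valuations of all seeds at once. The standard monomials identify the value semigroups of two seeds $s$ and $s'$ through $\g_{s'}\circ\g_s^{-1}$. Thus the algebraic wall-crossing of Escobar and Harada \cite{EH} is the tropicalized cluster mutation, as shown for $\Gr(2,\C^N)$ in \cite{BMN}.
\end{Remark}

\subsection{Universal coefficients}

A row $\rho\in\Z^n$ can be written as $\rho=\tB^T\nu$ with $\nu\in\mathbb Q^m$. Changing $\nu$ changes $\val_\nu(\vartheta_p)$ by a linear function of $p$. We may therefore call $\rho$ \emph{admissible} if $\nu$ is. Given rows $\rho_1,\dots,\rho_l$, let $A^\rho$ be the upper cluster algebra obtained by appending them to $\tB$. Neither the new frozen variables $u_1,\dots,u_l$ nor the $x_j$ with $j\in J$ are inverted in $A^\rho$.

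\begin{Theorem}\label{thm:univ}
If the rows $\rho_i=\tB^T\nu_i$ are admissible, then
\[
A^\rho\cong\tilde A\otimes_{\C[\mathsf M]}\C[u_1,\dots,u_l],\qquad\text{where}\quad\mathbf t^\mu\mapsto\prod_iu_i^{w_{\nu_i}(\mu)} .
\]
This applies to principal coefficients at any seed. It applies to arbitrary rows if the $\g$-fan of $Q^{\rm op}$ is dense.
\end{Theorem}

\begin{proof}
Write $\mathbf w=(w_{\nu_1},\dots,w_{\nu_l})$. We have $w_{\nu_i}(\alpha)\equiv\nu_i\cdot\g(\alpha)$ modulo $\Z$, so $\mathbf w(\mathsf M)\subseteq\N^l$.

Adjoin rational powers of the $u_i$, and let $\varphi$ be the substitution $x_j\mapsto x_j\prod_iu_i^{(\nu_i)_j}$. By the separation formula \cite{FZ}, $\varphi$ sends every cluster variable to the corresponding cluster variable of the extended matrix, up to a monomial in $\mathbf u$. So $\varphi$ identifies the two upper cluster algebras once all rational powers of the $u_i$ are adjoined.

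The elements $\Theta^\alpha:=\mathbf u^{-\mathbf w(\alpha)}\varphi(\vartheta^\alpha)$ involve only integral powers of $\mathbf u$. Hence the standard ones form a $\C[\mathbf u^{\pm1}]$-basis of $A^\rho[\mathbf u^{-1}]$. By construction, the $\Theta^\alpha$ satisfy the pulled back relations $\tilde R_{ab}$.

It remains to show that $\phi=\sum c_{\beta,e}\mathbf u^e\Theta^\beta$ lies in $A^\rho$ exactly when all occurring exponents $e$ are non-negative. Group the terms according to $e'=e-\mathbf w(\beta)$, so that $\phi=\sum\mathbf u^{e'}\varphi(\phi_{e'})$ with $\phi_{e'}\in A$. Different summands have no Laurent monomial in common. So the order of $\phi$ in $u_i$ is $\min_{e'}\big(e'_i+\val_{\nu_i}(\phi_{e'})\big)$. By \eqref{eq:adapted}, this is the least $e_i$ that occurs.

The last two claims follow from parts $(ii)$ and $(iii)$ of Proposition~\ref{prop:weights}.
\end{proof}

\section{Scattering diagrams and semistable modules}\label{sec:walls}

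Let $\mathfrak D$ be the cluster scattering diagram of $Q$ in $\R^n$. We represent it by walls whose functions are positive powers of binomials $1+\mathbf y^d$, as in \cite{GHKK}. The normal vector of such a wall is $d\in\N^n$.

\begin{Definition}\label{def:cut}
An \emph{acyclic cut} of $(Q,W)$ is a set of arrows that contains exactly one arrow of each cycle of $W$, counted with multiplicity, and whose removal makes $Q$ acyclic.
\end{Definition}

Give the arrows of the cut degree $1$ and the others degree $0$. Each graded piece of $\C Q$ is then finite-dimensional, and $W$ is a polynomial of degree $1$. As $\Lambda$ is finite-dimensional, it equals the uncompleted Jacobian algebra. So the $\Lambda$-modules are exactly the critical points of $\tr W$ on the representation spaces of $Q$.

\begin{Example}\label{ex:words}
The mutable quiver of a reduced word in a symmetric Kac--Moody Weyl group has a reddening sequence \cite{GLS}. It has a rigid, hence nondegenerate, potential \cite[Theorem~6.5]{BIRS}. Each cycle of this potential consists of an arrow $b$ following a fixed acyclic orientation of the Dynkin graph, an opposite arrow $b^*$, and a horizontal path. The arrows $b^*$ form an acyclic cut; compare \cite{ART}.
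\end{Example}

\begin{Theorem}\label{thm:walls}
Suppose that $(Q,W)$ has an acyclic cut, and let $\xi\in\mathbb Q^n$. Then the dimension vectors of the $\xi$-semistable $\Lambda$-modules span the same subspace as the normal vectors of the walls of $\mathfrak D$ containing $\xi$.
\end{Theorem}

Before the proof we recall what is needed about quantization. Fix $k>0$. Consider the algebra with basis $\mathbf y^d$, $d\in\N^n$, and product $\mathbf y^d\mathbf y^e=t^{d^TBe}\mathbf y^{d+e}$, modulo the terms with $|d|>k$. For $\eta\in\R^n$, a series $G$ with constant term $1$ factors uniquely as $G=G^\eta_+G^\eta_0G^\eta_-$. Here each factor has constant term $1$, and its other terms satisfy $\eta\cdot d>0$, $\eta\cdot d=0$ and $\eta\cdot d<0$, respectively. With $q=t^2$, the quantum dilogarithm is
\[
\mathbb E(y)=\sum_{j\ge0}\frac{t^{j^2}y^j}{(q^j-1)(q^j-q)\cdots(q^j-q^{j-1})} .
\]
We use the following facts.
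\begin{itemize}
\item[(F1)] The diagram $\mathfrak D$ has a consistent quantization with the same walls \cite{DM}. Its wall functions are products of series $\mathbb E(t^i\mathbf y^d)$. The cluster cones are chambers, and the function on a facet of a cluster cone with primitive normal $c\in\N^n$ is $\mathbb E(\mathbf y^c)$. Let $G$ be the path-ordered product from the positive to the negative orthant. Then $G_0^\eta$ is a product of functions of walls containing $\eta$.
\item[(F2)] For $\eta$ in the interior of a cluster cone, there is no non-zero $\eta$-semistable $\Lambda$-module. For $\eta$ general on a facet with primitive normal $c$, the $\eta$-semistable modules are the direct sums of copies of one module $Y$. It satisfies $\dv Y=c$, $\operatorname{End}(Y)=\C$ and $\Ext^1(Y,Y)=0$. See \cite{Nag,Bri,Mou}.
\item[(F3)] If $\eta$ lies on a wall of $\mathfrak D$, then some non-zero $\eta$-semistable $\Lambda$-module has dimension vector proportional to the normal vector of that wall \cite{Qin,Mou}.
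\end{itemize}

The proof replaces Euler characteristics by exponential sums over a finite field and shows that these cannot cancel. The sums were introduced by Mozgovoy \cite{Moz}, and the use of a circle action follows Behrend, Bryan and Szendr\H oi \cite{BBS}. Comparing two diagrams along a reddening path is the method of \cite{Qin}.

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
One inclusion is (F3). For the other, let $X\ne0$ be a $\xi$-semistable $\Lambda$-module, and put $k=|\dv X|$ and $v=k\mathbf 1$.

\medskip\noindent{\it Step 1: framed moduli spaces.}
Let $\eta\in\mathbb Q^n$ and $d\in\N^n$ satisfy $\eta\cdot d=0$. Consider $\eta$-semistable representations $M$ of the quiver $Q$, without relations, of dimension vector $d$. Equip them with $v_i$ vectors in $M_i$ for each $i$, not all contained in a proper subrepresentation $L$ with $\eta(L)=0$. These data have no non-trivial automorphisms. Their moduli space $\mathcal M^\eta_d$ is smooth of dimension $v\cdot d-\chi(d,d)$, where $\chi$ is the Euler form of $Q$. It is projective over the affine quotient of the representation space \cite{ER}. Let $Z^\eta_d\subseteq\mathcal M_d^\eta$ be the critical scheme of $\tr W$, which parametrizes the framed $\Lambda$-modules.

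The group $\mathbb G_m$ acts by scaling the arrows of the cut, and $\tr W$ has weight $1$. Limits at $0$ exist in the affine quotient, and hence in $\mathcal M^\eta_d$. The scheme $Z^\xi_{\dv X}$ is non-empty, because $X$ can be framed by a spanning set. So it contains a fixed point.

The reddening sequence gives a path from the positive to the negative orthant through cluster cones. We choose it to cross the hyperplanes $d^\perp$, $0<|d|\le k$, one at a time, at general rational points $\eta_1,\dots,\eta_l$. Let $0<|d|\le k$ and apply (F2). If $\eta_i$ is interior to a cluster cone, then $Z_d^{\eta_i}$ is empty. If $\eta_i$ lies on a facet with normal $c$, then $Z^{\eta_i}_{jc}\cong\Gr(j,\C^{v\cdot c})$. This holds as schemes, because $\Ext^1(Y,Y)=0$.

Only finitely many schemes are involved. We spread them out over a finitely generated subring of $\C$ and specialize to a finite field $\mathbb F_q$. We do so in such a way that the descriptions of the $Z_d^{\eta_i}$ persist and $Z^\xi_{\dv X}$ has a rational fixed point. Put $t=\sqrt q$, and fix a non-trivial additive character $\psi$ of $\mathbb F_q$.

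\medskip\noindent{\it Step 2: positivity.}
Write $\mathcal M=\mathcal M^\eta_d$ and $Z=Z_d^\eta$. We claim that
\begin{equation}\label{eq:BB}
N_d^\eta:=\sum_{M\in\mathcal M(\mathbb F_q)}\psi(\tr W(M))=\sum_{z\in Z^{\mathbb G_m}(\mathbb F_q)}q^{\dim T_z^+\mathcal M},
\end{equation}
where $T^+$ denotes the part of the tangent space of positive weight.

By Bia\l ynicki-Birula's theorem, the points attracted to a rational fixed point $z$ form an affine space equivariantly isomorphic to $T_z^+\mathcal M$. A function of weight $1$ on this space is linear. So the restriction of $\tr W$ vanishes if and only if its differential at $z$ vanishes on $T_z^+\mathcal M$. That differential vanishes on the other weight spaces in any case, so the condition is $z\in Z$. The sum of $\psi$ over the values of a non-zero linear function is zero. This proves \eqref{eq:BB}. In particular,
\begin{equation}\label{eq:positive}
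N^\xi_{\dv X}>0 .
\end{equation}

Suppose now that $Z$ is smooth and equidimensional. The Hessian of $\tr W$ is then nondegenerate on $T_z\mathcal M/T_zZ$, and it pairs weight $i$ with weight $1-i$. So exactly half of this quotient has positive weight. Counting the points of $Z$ by attracting sets, we get
\begin{equation}\label{eq:MorseBott}
N^\eta_d=t^{\dim\mathcal M-\dim Z}\,|Z(\mathbb F_q)| .
\end{equation}

\medskip\noindent{\it Step 3: wall-crossing.}
For a function $\kappa$ on isomorphism classes of representations of $Q$ over $\mathbb F_q$, put
\[
\int\kappa:=\sum_M\frac{\kappa(M)\,\psi(\tr W(M))}{|\operatorname{Aut}M|}\,t^{\chi(M,M)}\,\mathbf y^{\dv M}.
\]
Let $(\kappa*\lambda)(M)=\sum_{L\subseteq M}\kappa(L)\lambda(M/L)$ be the Hall product. The function $\tr W$ is additive on short exact sequences, and $\chi(d,e)-\chi(e,d)=d^TBe$. So Riedtmann's formula gives $\int\kappa*\lambda=\int\kappa\int\lambda$.

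Let $H=\int1$. Filtering each representation by its smallest and largest $\eta$-maximizers shows that $H_0^\eta=\int1_\eta$, where $1_\eta$ is the indicator function of the $\eta$-semistable representations. Any tuple of vectors in a semistable representation lies in a smallest subrepresentation $L$ with $\eta(L)=0$. Sorting the tuples by $L$ and integrating gives
\begin{equation}\label{eq:framed}
H_0^\eta(q^v\mathbf y)=\Big(\sum_dt^{\chi(d,d)}N^\eta_d\,\mathbf y^d\Big)H_0^\eta(\mathbf y).
\end{equation}
On the left, $\mathbf y^d$ is replaced by $q^{v\cdot d}\mathbf y^d$. As all entries of $v$ are positive, the series in brackets determines $H_0^\eta$.

\medskip\noindent{\it Step 4: comparison.}
If $\eta_i$ is interior to a cluster cone, then $H_0^{\eta_i}=1$ by \eqref{eq:BB} and \eqref{eq:framed}. If $\eta_i$ lies on a facet with normal $c$, then by \eqref{eq:MorseBott} the series in brackets is
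\[
\sum_jt^{j^2}\,\big|\Gr(j,\mathbb F_q^{\,v\cdot c})\big|\,\mathbf y^{jc}.
\]
This is also the series for the quiver with one vertex and no arrows, framed by $v\cdot c$ vectors. For that quiver $\int1=\mathbb E$. Hence $H_0^{\eta_i}=\mathbb E(\mathbf y^c)$.

Along the path, $H^\eta_+$ passes from $H$ to $1$. It changes only at the points $\eta_i$, where it is multiplied on the right by $(H_0^{\eta_i})^{\mp1}$. The same is true for $G$, and $G_0^{\eta_i}=H_0^{\eta_i}$ by (F1). So $H=G$ at $t=\sqrt q$, and therefore $H_0^\xi=G_0^\xi$.

By \eqref{eq:positive} and \eqref{eq:framed}, $\dv X$ is a sum of exponents occurring in $G_0^\xi$. By (F1) it lies in the span of the normal vectors of the walls containing $\xi$.
\end{proof}

We say that a wall \emph{crosses} an open segment if it meets the segment and its hyperplane does not contain it.

\begin{Corollary}\label{cor:walls}
Suppose that $(Q,W)$ has an acyclic cut. Then $p,q\in\Z^n$ are compatible if and only if no wall of $\mathfrak D$ crosses the open segment between them. In particular, $\Delta$ is determined by $\mathfrak D$.
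\end{Corollary}

\begin{proof}
A crossing point $\xi$ is rational. By Theorem~\ref{thm:walls} there is a $\xi$-semistable module $X$ with $p(X)\ne q(X)$. These two numbers have opposite signs. So $f_X(\xi)=0<f_X(p)+f_X(q)$, and $f_X$ is not linear on the segment.

Conversely, suppose that some $f_X$ has a corner at a point $\xi$ of the open segment. Then $\xi$ is rational, and $p-q$ takes different values on two $\xi$-maximizers $L$ and $L'$. The modules $L/(L\cap L')$ and $L'/(L\cap L')$ are $\xi$-semistable, and $p-q$ is non-zero on one of them. By Theorem~\ref{thm:walls}, a wall crosses the segment at $\xi$.
\end{proof}

\section{Surfaces and Grassmannians}\label{sec:applications}

\subsection{Marked surfaces}

Let $\Sigma$ be a connected marked surface other than a once-punctured closed surface, and let $Q$ be the quiver of a triangulation. Then $Q$ has a reddening sequence \cite{Mil}, and the $\g$-fans of $Q$ and $Q^{\rm op}$ are dense \cite{Yur}. Let $\tB$ be any full rank extension of $B$, for example the one with principal coefficients. By Proposition~\ref{prop:weights}$(iii)$, the set $J$ is arbitrary.

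By a \emph{curve} we mean a tagged arc, or a simple closed curve that bounds neither a disc nor a once-punctured disc. Two curves are \emph{disjoint} if they do not cross and, in the case of two arcs, their tags are compatible. We use three known facts.
\begin{itemize}
\item[(S1)] Negative shear coordinates define a bijection $\g$ from multisets of pairwise disjoint curves to $\Z^n$. It is additive, commutes with mutation, and extends the $\g$-vectors of tagged arcs \cite{Rea2}.
\item[(S2)] If the vectors of two such multisets are sign-coherent in every seed, then all their curves are pairwise disjoint \cite{Rea2}.
\item[(S3)] If a tagged arc $\gamma$ crosses a closed curve $c$ and $D_c$ is the Dehn twist, then $\g(D_c^l\gamma)/l$ tends to a positive multiple of $\g(c)$ as $l\to\infty$ \cite{Yur}.
\end{itemize}

\begin{Theorem}\label{thm:surfaces}
The complex $\Delta$ is the complex of pairwise disjoint curves on $\Sigma$, and the standard monomials are the bangles. Moreover, $C\cap\trop(I)=\trop^+(I)$, all initial ideals in this set are prime, and every $A^\rho$ is a pull-back of $\tilde A$.
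\end{Theorem}

\begin{proof}
We first show that disjoint curves have compatible vectors. Two disjoint arcs lie in a cluster, so Lemma~\ref{lem:mutation} applies.

Let an arc $\delta$ be disjoint from a closed curve $c$. A tagged triangulation containing $\delta$ contains an arc $\gamma$ crossing $c$. All arcs $D_c^l\gamma$ are disjoint from $\delta$. Compatibility is a closed condition, so $\g(\delta)$ and $\g(c)$ are compatible by (S3).

Let $c$ and $c'$ be distinct disjoint closed curves. Some component of $\Sigma\setminus(c\cup c')$ contains a marked point, and we may assume that it is adjacent to $c$. The curve $c$ is essential and not parallel to $c'$. So there is an arc $\gamma$ in $\Sigma\setminus c'$ that crosses $c$. By the previous case, every $\g(D_c^l\gamma)$ is compatible with $\g(c')$. By (S3), so is $\g(c)$.

Conversely, Lemma~\ref{lem:mutation} and (S2) show that compatible integral vectors come from multisets of mutually disjoint curves. By (S1), the primes are therefore exactly the vectors of single curves, and $\Delta$ is as claimed.

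The theta function of a closed curve is its loop element \cite{MQ}, so the standard monomials are the bangles. The remaining claims are Theorems~\ref{thm:faces} and~\ref{thm:univ}.
\end{proof}

\subsection{Grassmannians}

Let $A_{k,N}$ be the Pl\"ucker algebra of $\Gr(k,\C^N)$, where $2\le k\le N-2$, with the cluster structure of \cite{Sco}.

\begin{Theorem}\label{thm:Gr}
The frozen variables and the prime theta functions give a presentation $A_{k,N}\cong S/I$ with finitely many generators in each degree. It has the following properties.
\begin{itemize}
\item[$(i)$] The ideal $I$ has the initial ideal $I_\Delta$. Two primes span an edge of the flag complex $\Delta$ if and only if no wall of the cluster scattering diagram crosses the open segment between them.
\item[$(ii)$] The toric degeneration of every seed comes from a face of $C$ and is a fiber of $\tilde A$.
\item[$(iii)$] We have $C\cap\trop(I)\subseteq\trop^+(I)$. If $(k-2)(N-k-2)\le4$, then equality holds and every $A_{k,N}^\rho$ is a pull-back of $\tilde A$.
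\end{itemize}
\end{Theorem}

\begin{proof}
The rectangles seed has full rank, and its mutable quiver is that of a reduced word of type $\mathtt A$. So Example~\ref{ex:words} applies.

In this seed, one frozen vertex has as its row a unit vector. By cyclic symmetry, every frozen vertex has a non-negative row in some seed. Hence we may take $J$ to be the set of all frozen vertices. The algebra $U$ is the localization of $A_{k,N}$ at the frozen variables \cite{Sco,MS}. These are prime elements of the factorial ring $A_{k,N}$, and $\val_{e_j}$ is the order of vanishing along $x_j=0$. So $A=A_{k,N}$.

Theta functions are homogeneous and linearly independent, so there are finitely many generators in each degree. If $(k-2)(N-k-2)\le4$, then the $\g$-fans of $Q$ and $Q^{\rm op}$ are dense \cite{PY}. Now apply Theorems~\ref{thm:family}, \ref{thm:faces} and~\ref{thm:univ}, and Corollary~\ref{cor:walls}.
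\end{proof}

\begin{thebibliography}{99}

\bibitem{ART} Amiot C., Reiten I., Todorov G., The ubiquity of generalized cluster categories, \emph{Adv. Math.} \textbf{226} (2011).

\bibitem{BKT} Baumann P., Kamnitzer J., Tingley P., Affine Mirkovi\'c--Vilonen polytopes, \emph{Publ. Math. IH\'ES} \textbf{120} (2014).

\bibitem{BBS} Behrend K., Bryan J., Szendr\H oi B., Motivic degree zero Donaldson--Thomas invariants, \emph{Invent. Math.} \textbf{192} (2013).

\bibitem{Bos} Bossinger L., Tropical totally positive cluster varieties, arXiv:2208.01723.

\bibitem{BMN} Bossinger L., Mohammadi F., N\'ajera Ch\'avez A., Families of Gr\"obner degenerations, Grassmannians and universal cluster algebras, \emph{SIGMA} \textbf{17} (2021), 059.

\bibitem{Bri} Bridgeland T., Scattering diagrams, Hall algebras and stability conditions, \emph{Algebr. Geom.} \textbf{4} (2017).

\bibitem{BIRS} Buan A.B., Iyama O., Reiten I., Smith D., Mutation of cluster-tilting objects and potentials, \emph{Amer. J. Math.} \textbf{133} (2011).

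\bibitem{CMMM} Cheung M.-W., Magee T., Mandel T., Muller G., Valuative independence and cluster theta reciprocity, arXiv:2505.09585.

\bibitem{DM} Davison B., Mandel T., Strong positivity for quantum theta bases of quantum cluster algebras, \emph{Invent. Math.} \textbf{226} (2021).

\bibitem{DWZ} Derksen H., Weyman J., Zelevinsky A., Quivers with potentials and their representations II, \emph{J. Amer. Math. Soc.} \textbf{23} (2010).

\bibitem{ER} Engel J., Reineke M., Smooth models of quiver moduli, \emph{Math. Z.} \textbf{262} (2009).

\bibitem{EH} Escobar L., Harada M., Wall-crossing for Newton--Okounkov bodies and the tropical Grassmannian, \emph{Int. Math. Res. Not.} (2022).

\bibitem{Fei} Fei J., Tropical $F$-polynomials \& general presentations, \emph{J. Lond. Math. Soc.} \textbf{107} (2023).

\bibitem{FZ} Fomin S., Zelevinsky A., Cluster algebras IV: Coefficients, \emph{Compos. Math.} \textbf{143} (2007).

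\bibitem{GLS} Gei\ss\ C., Leclerc B., Schr\"oer J., Kac--Moody groups and cluster algebras, \emph{Adv. Math.} \textbf{228} (2011).

\bibitem{GHK} Gross M., Hacking P., Keel S., Birational geometry of cluster algebras, \emph{Algebr. Geom.} \textbf{2} (2015).

\bibitem{GHKK} Gross M., Hacking P., Keel S., Kontsevich M., Canonical bases for cluster algebras, \emph{J. Amer. Math. Soc.} \textbf{31} (2018).

\bibitem{INT} Ilten N., N\'ajera Ch\'avez A., Treffinger H., Deformation theory for finite cluster complexes, arXiv:2111.02566.

\bibitem{INT2} Ilten N., N\'ajera Ch\'avez A., Treffinger H., Cluster-like commutative counterparts for $\tau$-tilting finite algebras, arXiv:2612.31857.

\bibitem{IS} Ilten N., So K., Gr\"obner cones for finite type cluster algebras, arXiv:2501.07065.

\bibitem{KD} Keller B., Demonet L., A survey on maximal green sequences, \emph{Contemp. Math.} \textbf{758} (2020).

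\bibitem{MQ} Mandel T., Qin F., Bracelets bases are theta bases, arXiv:2301.11101.

\bibitem{Mil} Mills M., Maximal green sequences for quivers of finite mutation type, \emph{Adv. Math.} \textbf{319} (2017).

\bibitem{Mou} Mou L., Scattering diagrams of quivers with potentials and mutations, arXiv:1910.13714.

\bibitem{Moz} Mozgovoy S., On the motivic Donaldson--Thomas invariants of quivers with potentials, arXiv:1103.2902.

\bibitem{MS} Muller G., Speyer D., Cluster algebras of Grassmannians are locally acyclic, \emph{Proc. Amer. Math. Soc.} \textbf{144} (2016).

\bibitem{Nag} Nagao K., Donaldson--Thomas theory and cluster algebras, \emph{Duke Math. J.} \textbf{162} (2013).

\bibitem{PY} Plamondon P.-G., Yurikusa T., Tame algebras have dense $\g$-vector fans (with an appendix by B.~Keller), arXiv:2007.04215.

\bibitem{Qin} Qin F., Bases for upper cluster algebras and tropical points, \emph{J. Eur. Math. Soc.} \textbf{26} (2024).

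\bibitem{Rea} Reading N., Universal geometric cluster algebras, \emph{Math. Z.} \textbf{277} (2014).

\bibitem{Rea2} Reading N., Universal geometric cluster algebras from surfaces, \emph{Trans. Amer. Math. Soc.} \textbf{366} (2014).

\bibitem{RS} Reading N., Stella S., Mutation of theta functions, arXiv:2603.19391.

\bibitem{RS2} Reading N., Stella S., Neighboring seeds in affine type: Universal coefficients and finite mutation-type, arXiv:2607.26130.

\bibitem{Sco} Scott J.S., Grassmannians and cluster algebras, \emph{Proc. London Math. Soc.} \textbf{92} (2006).

\bibitem{YZ} Yan J., Zhu S., A decomposition theory for TF equivalence, arXiv:2612.19547.

\bibitem{Yur} Yurikusa T., Density of $\g$-vector cones from triangulated surfaces, \emph{Int. Math. Res. Not.} (2020).

\end{thebibliography}

\end{document}
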